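\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\cl}{\overline}
\newcommand{\Tri}{\mathcal T}
\newcommand{\normi}[1]{\|#1\|_\infty}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The maximal growth of the vorticity gradient]
{The maximal growth of the vorticity gradient for two-dimensional Euler flows on domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Euler equations on bounded domains with corners, with no symmetry assumption. If the corners are acute, the vorticity gradient is at most $\exp(Ce^{\kappa t})$, where $\pi\kappa$ is the oscillation of the initial vorticity. We show that in every such domain this bound is attained, up to the value of $C$, by arbitrarily small smooth perturbations of a constant vorticity. The growth takes place exponentially close to the vertex, and it disproves the single exponential bound suggested by Itoh, Miura and Yoneda. At right and obtuse corners Lipschitz continuity can be lost immediately, but we prove that continuity up to the boundary is always preserved. Hence the critical angle for continuity is $\pi$ rather than $\pi/2$.
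\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded simply connected domain. The vorticity $\omega$ of an ideal fluid in $\Omega$ satisfies
\begin{equation}\label{eq:Euler}
\omega_t+u\cdot\nabla\omega=0,\qquad \omega(x,0)=\omega_0(x).
\end{equation}
The velocity is tangent to the boundary and is recovered from
\begin{equation}\label{eq:BS}
u=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi),\qquad
\Delta\psi=\omega,\qquad \psi|_{\partial\Omega}=0 .
\end{equation}
By a solution we mean a distributional solution with $\omega\in L^\infty(\Omega\times(0,\infty))$. The particle trajectories and the flow map $\Phi_t(X)=\gamma_X(t)$ are given by
\begin{equation}\label{eq:traj}
\dot\gamma_X(t)=u(\gamma_X(t),t),\qquad \gamma_X(0)=X\in\Omega .
\end{equation}

On smooth domains, global regularity goes back to Wolibner \cite{W} and H\"older \cite{H}, and $\normi{\nabla\omega(t)}$ grows at most double exponentially. Kiselev and \v Sver\'ak \cite{KS} showed that this growth occurs on a disk, and asked whether it occurs on an arbitrary smooth domain. Xu \cite{X} treated domains with an axis of symmetry. Zlato\v s \cite{Z} proved that $\limsup t^{-1}\log\log\normi{\nabla\omega(t)}\le\frac2\pi\normi{\omega_0}$, with equality for suitable data on the half-plane and on smooth symmetric domains. All of these examples are odd under a reflection. Chen and Zhang \cite{CZ} recently gave an example on the whole plane, with non-integrable vorticity.

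On nonsmooth domains, global solutions exist by G\'erard-Varet and Lacave \cite{GL}. Lacave, Miot and Wang \cite{LMW} proved uniqueness for corners of angle at most $\pi/2$. For obtuse corners uniqueness is known under further conditions on the data \cite{LZ,AN1}. Kiselev and Zlato\v s \cite{KZ} found finite time loss of continuity on a domain with cusps.

The growth of the vorticity gradient at a corner was studied by Itoh, Miura and Yoneda \cite{IMY1,IMY2}. For an acute corner at $0$ and Lipschitz data, \cite[Theorem 1.2]{IMY2} states that
\begin{equation}\label{eq:quot}
\sup_{x\in\Omega}\frac{|\omega(x,t)-\omega(0,t)|}{|x|}
\end{equation}
grows at most exponentially, and that this is sharp. For arbitrary pairs of points it gives a H\"older estimate with exponent $e^{-Ct}$. In \cite[Remark 1.3]{IMY2} the authors suggest that $\omega(t)$ should be Lipschitz in all of $\Omega$, with at most exponential growth. Since then, Elgindi and Jeong \cite{EJ} have obtained H\"older estimates for $\nabla u$ on acute sectors. Choi \cite{C} proved that Lipschitz regularity propagates on infinite acute sectors, with a double exponential bound, and Guo \cite{G} proved Sobolev well-posedness on bounded curvilinear polygons. These works leave the true growth rate open. We determine it here.

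\begin{defn}\label{defn:domain}
A point $\xi\in\partial\Omega$ is a \emph{corner of angle $\theta$} if near $\xi$ the domain coincides with an open sector of vertex $\xi$ and opening $\theta$. A bounded Jordan domain is \emph{admissible} if its boundary is $C^{2,\alpha_0}$, for some $\alpha_0\in(0,1)$, except at finitely many corners with angles in $(0,\pi)$.
\end{defn}

We single out one corner and choose coordinates so that, for some $r_0\in(0,1)$,
\begin{equation}\label{eq:domain}
\Omega\cap B(0,r_0)=\{x:0<|x|<r_0,\ 0<\arg x<\theta\}.
\end{equation}
We put $\beta=\pi/\theta$ and $\osc f=\sup f-\inf f$. For $\theta<\pi/2$ we also put
\[
\lambda=\tfrac12\tan\theta,\qquad
\Tri(p)=\{x:0<x_1<p,\ 0<x_2<x_1\tan\theta\}.
\]
Our main result is the following.

\begin{thm}\label{thm:acute}
Let $\Omega$ be an admissible domain satisfying \eqref{eq:domain}, all of whose corners are acute. Let $\omega_0$ be Lipschitz and nonconstant, and put $\kappa=\frac1\pi\osc\omega_0$.

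\noindent\textup{(a)} The solution remains Lipschitz. There is $C$ depending only on $\Omega$ such that
\begin{equation}\label{eq:upper}
\normi{\nabla\omega(t)}\le\normi{\nabla\omega_0}
\exp\Big(C\|\omega_0\|_{W^{1,\infty}}\frac{e^{\kappa t}-1}{\kappa}\Big)
\quad\text{for }t\ge0 .
\end{equation}
\textup{(b)} There is $\delta\in(0,\frac12)$ depending only on $\Omega$ with the following property. Let $\eta,p_0\in(0,\delta]$ and $\omega_0=1+\eta\rho_0$, where $0\le\rho_0\le1$ and
\begin{equation}\label{eq:data}
\rho_0=0\ \text{ on }\Tri(p_0),\qquad
\rho_0=1\ \text{ on }\{x\in\Omega:|x|<2p_0,\ x_1>(1+\delta)p_0\}.
\end{equation}
Then $\kappa=\eta/\pi$, and there is $c>0$ depending only on $\Omega$ and $\eta$ such that
\begin{equation}\label{eq:lower}
\|\nabla\omega(t)\|_{L^\infty(\Omega\cap B(0,\,2p_0e^{-\lambda t/2}))}
\ge\eta\exp(ce^{\kappa t})\quad\text{for }t\ge0 .
\end{equation}
In particular $\log\log\normi{\nabla\omega(t)}=\kappa t+O(1)$ as $t\to\infty$.
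\end{thm}

\begin{rem}
By (b), the suggested exponential bound fails in every domain of Theorem \ref{thm:acute}. It fails even in exponentially small neighborhoods of the vertex, although \eqref{eq:quot} grows only exponentially. One may fix a smooth $\rho_0$ supported as close to the vertex as one likes and then take $\eta$ arbitrarily small. So the data can be arbitrarily close to the steady state $\omega\equiv1$ in every $C^k$. Away from the vertex, $\rho_0$ is an arbitrary Lipschitz function with values in $[0,1]$.
\end{rem}

\begin{rem}
Part (b) applies, for instance, to every acute triangle. To our knowledge it is the first example of double exponential growth of a globally Lipschitz solution on a bounded domain without symmetry. The proof needs the corner, and it does not answer the question of \cite{KS} for smooth domains. In (a) the new point is the exact exponent $\kappa$. It comes from a local version of the computation in \cite{Z}, applied after subtracting a constant from $\omega$. Note that away from the corners we assume more smoothness than the $C^{1,1}$ of \cite[Theorem 1.2(c)]{IMY2}.
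\end{rem}

We now turn to larger angles. The next theorem applies to every solution, so it does not depend on uniqueness.

\begin{thm}\label{thm:obtuse}
Let $\Omega$ be any admissible domain satisfying \eqref{eq:domain}, and let $\omega$ be a solution with $\omega_0\in C(\cl\Omega)$.

\noindent\textup{(a)} After modification on a null set, $\omega\in C(\cl\Omega\times[0,\infty))$.

\noindent\textup{(b)} Let $\theta=\pi/2$ and $\omega_0(0)>0$, and suppose that $|\omega_0(x_1,0)-\omega_0(0)|$ is comparable to $x_1$ for small $x_1>0$. Then for every $t>0$
\begin{equation}\label{eq:right}
\lim_{x_1\downarrow0}\frac{\log|\omega((x_1,0),t)-\omega(0,t)|}{\log x_1}
=\exp\Big(-\frac2\pi\omega_0(0)t\Big)<1 .
\end{equation}
\textup{(c)} Let $\pi/2<\theta<\pi$, $\omega_0\in C^1(\cl\Omega)$, $\omega_0\ge0$ and $\partial_1\omega_0(0)\ne0$. If $2-\beta<\alpha\le1$, then $\omega(t)$ is not $\alpha$-H\"older continuous at $0$ for any sufficiently small $t>0$.
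\end{thm}

\begin{rem}
In \cite[Remark 1.4]{IMY2} it is asked whether a double exponential upper bound holds for $\theta=\pi/2$. By (b) there is no finite bound, since \eqref{eq:quot} is infinite for all $t>0$. This much can also be read off from \cite[Lemma 3.3]{IMY2}. Formula \eqref{eq:right} gives the exact loss, whose mechanism is that of Bahouri and Chemin \cite{BC}.
\end{rem}

\begin{rem}
Part (a) corrects the first assertion of \cite[Theorem 1.6]{IMY2}, according to which continuity can be lost for $\pi/2<\theta<\pi$. The argument there assigns two values to $\omega(0,t)$. One is carried by a boundary trajectory that reaches the vertex, and the other by the constant trajectory. However, the constant trajectory is not a limit of interior trajectories in that example, so its value is not seen from inside $\Omega$. Loss of continuity at symmetric corners of angle larger than $\pi$ does occur; see Remark \ref{rem:reentrant}.
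\end{rem}

The proof of Theorem \ref{thm:acute}(b) uses the expansion of the velocity and the shrinking region of maximal vorticity introduced in \cite{KS}. As in \cite{Z}, the region asymptotically fills a quadrant. The new ingredient is a substitute for odd symmetry. We work in the frame of a boundary particle that falls into the corner. The constant vorticity produces a shear which lets fluid cross the vertical segment above this particle in one direction only. The triangle between the particle and the vertex is therefore never reached by the perturbation, and this gives the strain a favorable sign at all small scales. Because the angle is acute, the perturbation at larger scales contributes only $O(\eta)$.

For Theorem \ref{thm:obtuse} we integrate the conformal factor along the boundary, which gives a coordinate in which trajectories pass through the vertex in a unique way. A change of variables of this type was used by Agrawal and Nahmod \cite{AN2} in a uniqueness problem.

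We identify $\R^2$ with $\C$, and write $B_r=B(0,r)$ and $B_r^+=B_r\cap\{x_2>0\}$. Integrals over planar sets are taken with respect to area. Unless stated otherwise, the constants $C,c>0$ and those implicit in $O(\cdot)$ and $\approx$ depend only on $\Omega$. We write $[f]_\alpha$ for the H\"older seminorm, and measure $\nabla u$ in the operator norm.

\section{Preliminaries}

For $f\in L^\infty(\Omega)$, let $\psi[f]$ and $u[f]$ be given by \eqref{eq:BS} with $f$ in place of $\omega$. Then $\psi[f]\in C(\cl\Omega)$, and by the maximum principle
\begin{equation}\label{eq:max}
|\psi[f]|\le\normi f\,|\psi[1]|\le C\normi f .
\end{equation}
For a real function $\phi$ we put $W_\phi=\partial_1\phi-i\partial_2\phi$, so that $\nabla^\perp\phi=\cl{iW_\phi}$. The first lemma is a local form of the key lemma of \cite{KS}.

\begin{lem}\label{lem:disk}
Let $\Delta\phi=F$ in $B_1$, with $M=\normi\phi+\normi F<\infty$, and put
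\[
S(z,r)=\frac1{2\pi}\int_{r<|\zeta-z|<1/2}\frac{F(\zeta)}{(\zeta-z)^2}\,d\zeta .
\]
For distinct $z,z'\in B_{1/4}$ we have $|W_\phi(z)|\le CM$ and
\begin{equation}\label{eq:disk}
W_\phi(z')-W_\phi(z)=-(z'-z)S(z,|z'-z|)+O(M|z'-z|).
\end{equation}
In particular $\nabla\phi$ is log-Lipschitz in $B_{1/4}$. If $F$ is odd in $\zeta_2$, then
\begin{equation}\label{eq:odd}
\nabla^\perp\phi(z)-\nabla^\perp\phi(0)
=(-z_1,z_2)\,\frac2\pi\int_{B^+_{1/2}\setminus B_{|z|}}
\frac{\zeta_1\zeta_2}{|\zeta|^4}F(\zeta)\,d\zeta+O(M|z|).
\end{equation}
\end{lem}

\begin{proof}
The function $\phi$ differs from the Newtonian potential of $F$ by a harmonic function of size $O(M)$. Hence
\begin{equation}\label{eq:Cauchy}
W_\phi(z)=\frac1{2\pi}\int_{B_1}\frac{F(\zeta)}{z-\zeta}\,d\zeta+H(z),
\end{equation}
where $H$ is holomorphic and $|H|+|H'|\le CM$ on $B_{1/2}$. This gives the bound on $W_\phi$. Let $r=|z'-z|$. The disk $B(z,2r)$ contributes $O(Mr)$ to the integral, both at $z$ and at $z'$. Outside this disk,
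\[
\frac1{z'-\zeta}-\frac1{z-\zeta}=-\frac{z'-z}{(\zeta-z)^2}+O\Big(\frac{r^2}{|\zeta-z|^3}\Big),
\]
and the last term contributes $O(Mr)$. Replacing $B_1\setminus B(z,2r)$ by the annulus in $S(z,r)$ changes the integral of $F(\zeta)(\zeta-z)^{-2}$ by $O(M)$. This proves \eqref{eq:disk}. Formula \eqref{eq:odd} follows from \eqref{eq:disk} at the origin, because $\zeta^{-2}-\bar\zeta^{-2}=-4i\zeta_1\zeta_2|\zeta|^{-4}$.
\end{proof}

\begin{lem}\label{lem:corner}
Let $\theta<\pi/2$. Near $0$ we have $|\psi[f](x)|\le C\normi f|x|^2$ and
\[
\psi[1]=\tfrac12x_2^2-\lambda x_1x_2+h,\qquad |\nabla^kh(x)|\le C|x|^{\beta-k}\quad(k=0,1,2).
\]
If all corners are acute, then $\nabla u[1]$ is bounded in $\Omega$.
\end{lem}

\begin{proof}
The polynomial has Laplacian $1$ and vanishes on both edges. So $h(w^{1/\beta})$ is harmonic in a half-disk and vanishes continuously on its diameter. By reflection, $h(x)=\operatorname{Im}H(x^\beta)$, where $H$ is holomorphic near $0$ and $H(0)=0$. This gives the bounds on $h$. Since $\beta>2$, the bound on $\psi[f]$ follows from \eqref{eq:max}. The last assertion follows from these bounds at each corner and from the Schauder estimates elsewhere.
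\end{proof}

We also use the local Kellogg--Warschawski theorem. It says that a conformal map of a disk onto $\Omega$ has continuous second derivative and nonvanishing first derivative up to each open arc that is mapped to a $C^{2,\alpha_0}$ arc of $\partial\Omega$. See \cite[Theorems 3.5 and 3.6]{P} and \cite[Section II.4]{GM}. Let $d(x)$ be the distance from $x$ to the set of corners.

\begin{lem}\label{lem:chart}
Let $x\in\cl\Omega$ and $d(x)>0$. There are $R\approx d(x)$ and a conformal map $g$ of $D=B_1$ or $D=B_1^+$ into $\Omega$ such that
\[
|g(w)-g(w')|\approx R|w-w'|,\qquad |g''|\le CR,\qquad
\Omega\cap B(x,cR)\subset g(D\cap B_{1/4}).
\]
If $D=B_1^+$, then $g$ maps the diameter into $\partial\Omega$.
\end{lem}

\begin{proof}
Near a corner we take $g$ to be a similarity. Fix a small $c_1>0$. If $x$ is within $c_1d(x)/8$ of the boundary, use the half-disk of radius $c_1d(x)$ centered at a nearest boundary point. Otherwise use $B(x,c_1d(x)/8)$. The rest of $\cl\Omega$ is compact. It is covered by finitely many interior disks and images of small half-disks under conformal maps of the half-plane onto $\Omega$. The Kellogg--Warschawski theorem gives the bounds for the latter.
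\end{proof}

In such a chart we put $\phi=R^{-2}\psi[f]\circ g$ and $F=R^{-2}|g'|^2f\circ g$, and extend both oddly if $D=B_1^+$. Then
\begin{equation}\label{eq:chart}
\Delta\phi=F\ \text{ in }B_1,\qquad W_{\psi[f]}\circ g=R^2W_\phi/g'\ \text{ in }D .
\end{equation}

\section{The key lemmas}

We begin with upper bounds for the velocity. Part (a) below is essentially known \cite{LMW,IMY2}.

\begin{lem}\label{lem:upper}
\textup{(a)} Every point of $\cl\Omega$ other than an obtuse corner has a neighborhood in $\cl\Omega$ on which $|u[f]|\le C\normi f$ and
\[
|u[f](x)-u[f](x')|\le C\normi f|x-x'|\log|x-x'|^{-1}.
\]
Here $C$ may depend on the neighborhood. Near an acute corner, $|u[f](x)|\le C\normi f\,d(x)$.

\noindent\textup{(b)} Suppose that all corners are acute. For $0<\alpha\le1$ and $0<\ell\le\frac12$,
\begin{equation}\label{eq:grad}
\normi{\nabla u[f]}\le\frac{\osc f}\pi\log\frac1\ell+C_\alpha\big(\normi f+\ell^\alpha[f]_\alpha\big).
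\end{equation}
\end{lem}

\begin{proof}
(a) Away from the corners, apply Lemma \ref{lem:disk} in a chart. At a right angle, apply it to the rescaled odd extension of $\psi[f]$ across both edges. Near an acute corner, Lemma \ref{lem:corner} gives $M\le C\normi f$ in every chart. By \eqref{eq:chart} we obtain $|u[f]|\le C\normi f\,d$, as well as the log-Lipschitz bound for $|x-x'|\le c\,d(x)$. For the other pairs of points use $d(x)+d(x')\le C|x-x'|$.

(b) Since $\nabla u[1]$ is bounded, we may subtract a constant and assume $\normi f=\frac12\osc f$. Now $M\le C\normi f$ in all charts. Let $x=g(w)$ with $w\in D\cap B_{1/4}$. By \eqref{eq:disk} and \eqref{eq:chart},
\begin{equation}\label{eq:limsup}
\limsup_{x'\to x}\frac{|u[f](x')-u[f](x)|}{|x'-x|}
\le\frac{R^2}{|g'(w)|^2}\sup_{0<r<\ell}|S(w,r)|+C\normi f .
\end{equation}
If $\zeta_2<0<w_2$, then $|\bar\zeta-w|\le|\zeta-w|$. Thus in both types of chart
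\[
|F(\zeta)|\le R^{-2}|g'(w)|^2\normi f\,(1+C|\zeta-w|)\quad\text{for }\zeta\in B_1 .
\]
A real function $k$ satisfies $|\int_0^{2\pi}k(\varphi)e^{-2i\varphi}d\varphi|\le\normi k\int_0^{2\pi}|\cos2\varphi|\,d\varphi=4\normi k$. Therefore
\[
\frac{R^2}{|g'(w)|^2}|S(w,\ell)|\le\frac2\pi\normi f\log\frac1\ell+C\normi f .
\]

It remains to estimate the part $|\zeta-w|<\ell$. Put $\chi=1$ if $D=B_1$, and $\chi(\zeta)=\sgn\zeta_2$ if $D=B_1^+$. Then
\[
F(\zeta)=F(w)\chi(\zeta)+O\big((\normi f+[f]_\alpha)|\zeta-w|^\alpha\big).
\]
The integral $\int_0^{2\pi}\chi(w+re^{i\varphi})e^{-2i\varphi}d\varphi$ vanishes if $\chi=1$ or $r<w_2$. Otherwise it is $O(w_2/r)$, since $\int_0^{2\pi}\sgn(\sin\varphi)e^{-2i\varphi}d\varphi=0$. Integrating against $dr/r$, we get
\[
|S(w,r)-S(w,\ell)|\le C_\alpha(\normi f+\ell^\alpha[f]_\alpha)\quad\text{for }r<\ell .
\]
Together with \eqref{eq:limsup}, this proves \eqref{eq:grad}.
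\end{proof}

Next we expand the velocity about a boundary point $p=(p,0)$ close to an acute corner. It is essential that \eqref{eq:shear} contains no logarithm.

\begin{lem}\label{lem:edge}
Let $\theta<\pi/2$ and $u=u[1+\eta\rho]$, where $\eta>0$ and $0\le\rho\le1$. For small $p>0$ put $R=p\sin\theta$, $\ve_0=\eta+p^{\beta-2}$ and
\[
I(r)=\frac2\pi\int_{B^+_{R/2}\setminus B_r}\frac{z_1z_2}{|z|^4}\rho(p+z)\,dz .
\]
Then $u(p)=(-\lambda p+O(\ve_0p),0)$. For $0<|y|<R/4$ with $y_2\ge0$,
\begin{equation}\label{eq:edge}
u(p+y)-u(p)=(y_2,0)+\big(\lambda+\eta I(|y|)\big)(-y_1,y_2)+O(\ve_0|y|).
\end{equation}
Moreover,
\begin{equation}\label{eq:shear}
u_1(p,x_2)-u_1(p,0)=x_2\big(1+O(\ve_0)\big)\quad\text{for }0\le x_2\le p\tan\theta .
\end{equation}
\end{lem}

\begin{proof}
By Lemmas \ref{lem:corner} and \ref{lem:upper}(a),
\[
u(x)=(x_2-\lambda x_1,\lambda x_2)+O(\ve_0p)\quad\text{on }\cl{\Tri(p)} .
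\]
This gives the formula for $u(p)$, and also \eqref{eq:shear} for $x_2\ge R/4$. The half-disk $p+B_R^+$ lies in $\Omega$, and there Lemma \ref{lem:corner} gives
\[
u[1](p+y)-u[1](p)=(y_2-\lambda y_1,\lambda y_2)+O(p^{\beta-2}|y|).
\]
The odd extension of $R^{-2}\psi[\rho](p+Rw)$ is bounded by $C$ on $B_1$. Applying \eqref{eq:odd} to it, we obtain \eqref{eq:edge}. The first component of \eqref{eq:edge} at $y_1=0$ is \eqref{eq:shear} for $x_2<R/4$.
\end{proof}

At an obtuse corner the velocity need not be log-Lipschitz, and we change coordinates. For $\pi/2<\theta<\pi$ put $a=2-2/\beta\in(0,1)$ and
\[
w=x^\beta,\qquad m(w)=\Big|\frac{dx}{dw}\Big|^2=\beta^{-2}|w|^{-a},\qquad
\tau(w)=\int_0^{w_1}m(\xi+iw_2)\,d\xi .
\]
Since $a<1$, the function $\tau$ is continuous on the closed upper half-plane. It is strictly increasing in $w_1$. So $Z=(\tau,w_2)$ is a homeomorphism of a neighborhood of $0$ in $\cl\Omega$ onto its image, and it is a diffeomorphism in the interior.

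\begin{lem}\label{lem:obtuse}
Let $\pi/2<\theta<\pi$ and $\normi f\le1$. Near the corner, the vector field $u[f]$ written in the coordinates $Z$ extends to a continuous field $b=(b_1,b_2)$ up to $w_2=0$. It satisfies $|b|\le C$ and
\begin{equation}\label{eq:normal}
|b_2|\le Cw_2\log w_2^{-1}.
\end{equation}
On $w_2=0$ we have $b=(V(\tau),0)$, where $V=\partial_2\phi$ with $\phi(w)=\psi[f](w^{1/\beta})$, and
\begin{equation}\label{eq:tangent}
|V(\tau)-V(\tau')|\le C|\tau-\tau'|\log|\tau-\tau'|^{-1}.
\end{equation}
\end{lem}

\begin{proof}
The odd extension of $\phi$ satisfies $|\Delta\phi|\le C|w|^{-a}$ in a disk about $0$. Since $a<1$, the representation \eqref{eq:Cauchy} holds on that disk and shows that $|\nabla\phi|\le C$ near $0$. We claim that for small $w,w'$ with $|w'|\le|w|=r$ and $\ell=|w-w'|$,
\begin{equation}\label{eq:weighted}
|\nabla\phi(w)-\nabla\phi(w')|\le Cr^{-a}\ell\log\ell^{-1}.
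\end{equation}
By \eqref{eq:Cauchy} it suffices to bound
\[
\int_{B_1}\frac{\ell\,|\zeta|^{-a}}{|\zeta-w||\zeta-w'|}\,d\zeta .
\]
The region $|\zeta|>2r$ contributes $O(\ell r^{-a})$. If $\ell\ge r/4$, we use $\ell\le|\zeta-w|+|\zeta-w'|$ to see that $|\zeta|\le2r$ contributes $O(r^{1-a})=O(\ell r^{-a})$. Suppose that $\ell<r/4$. On $|\zeta|<r/2$ both distances are at least $r/4$, which gives $O(\ell r^{-a})$. On $r/2\le|\zeta|\le2r$ we have $|\zeta|^{-a}\le Cr^{-a}$, which gives $O(r^{-a}\ell\log(r/\ell))$. This proves \eqref{eq:weighted}.

In the variable $w$, the equation $\dot x=u[f](x)$ reads $\dot w=m(w)^{-1}\nabla^\perp\phi(w)$. Since $\partial_1\phi=0$ on the real axis, \eqref{eq:weighted} with $w'=w_1$ gives \eqref{eq:normal}. Furthermore $\partial_1\tau=m$ and
\[
|\partial_2\tau|\le C\int_\R w_2|\xi+iw_2|^{-a-2}d\xi\le Cw_2^{-a}.
\]
Hence $b_1=\partial_2\phi+O(w_2^{1-a}\log w_2^{-1})$, and $b$ extends continuously as stated.

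Finally, for real $w,w'$ we have $c\,r^{-a}\ell\le|\tau-\tau'|\le C\ell^{1-a}$. So \eqref{eq:tangent} follows from \eqref{eq:weighted}.
\end{proof}

We can now construct the flow on $\cl\Omega$. That interior trajectories do not reach the boundary is due to Lacave and Zlato\v s \cite{LZ}. The point of the next lemma is the continuous extension.

\begin{lem}\label{lem:flow}
Let $\omega$ be a solution on an admissible domain. The trajectories \eqref{eq:traj} stay in $\Omega$, and $(X,t)\mapsto(\Phi_t(X),t)$ extends to a homeomorphism of $\cl\Omega\times[0,T]$ for each $T>0$. The extended trajectories solve $\dot\gamma=u(\gamma,t)$ away from the obtuse corners, and $\dot Z=b(Z,t)$ near them. Moreover,
\begin{equation}\label{eq:transport}
\omega(x,t)=\omega_0(\Phi_t^{-1}(x))\quad\text{almost everywhere}.
\end{equation}
\end{lem}

\begin{proof}
In this proof constants may depend on $\normi\omega$. By Lemma \ref{lem:upper}(a) and the bound $|\nabla\phi|\le C$ above, $u$ is bounded. Cover $\cl\Omega$ by finitely many neighborhoods as in Lemmas \ref{lem:upper}(a) and \ref{lem:obtuse}. We use the coordinates $x$ in the former and $Z$ in the latter. In each of them the vector field is bounded, measurable in time and continuous in space.

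In a neighborhood of the first kind, $u$ is log-Lipschitz and tangent to the boundary. So solutions of the ordinary differential equation are unique, and the distance $h$ to each boundary arc satisfies $|\dot h|\le Ch\log h^{-1}$. In a neighborhood of the second kind, \eqref{eq:normal} shows that a solution has either $w_2>0$ throughout or $w_2\equiv0$. It is unique in the first case by Lemma \ref{lem:upper}(a), and in the second case by \eqref{eq:tangent}. These statements hold in both directions of time. In particular an interior trajectory cannot converge to a boundary point in finite time, so $\Phi_t$ is a bijection of $\Omega$.

Let $\mathcal K$ be the closure of $\{\gamma_X:X\in\Omega\}$ in $C([0,T];\cl\Omega)$. It is compact because $u$ is bounded. By dominated convergence its elements solve the local equations. Hence the set of times at which two elements agree is open and closed. The continuous map
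\[
\mathcal K\times[0,T]\to\cl\Omega\times[0,T],\qquad(\gamma,t)\mapsto(\gamma(t),t),
\]
is therefore injective. Its image is compact and contains $\Omega\times[0,T]$, so it is a homeomorphism. Identifying $\mathcal K$ with $\cl\Omega$ by $\gamma\mapsto\gamma(0)$ gives the extension.

For \eqref{eq:transport}, let $\chi_0\in C_c^\infty(\Omega)$ and $\chi=\chi_0\circ\Phi_t^{-1}$. For $t\le T$ the support of $\chi$ stays in a compact subset of $\Omega$. Cutting off $\psi$ outside a neighborhood of this set gives a compactly supported, divergence-free, log-Lipschitz field in $L^\infty_tH^1(\R^2)$. By \cite{DL}, for such a field products of bounded solutions of the transport equation are locally solutions, and bounded solutions on $\R^2$ are unique and given by the flow. Thus $\chi\omega=(\chi_0\omega_0)\circ\Phi_t^{-1}$, which proves \eqref{eq:transport}.
\end{proof}

\section{Proof of Theorems \ref{thm:acute} and \ref{thm:obtuse}}

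In both theorems $\omega_0$ is continuous, and we take \eqref{eq:transport} as the definition of $\omega$ on $\cl\Omega\times[0,\infty)$. Then $\omega$ is continuous by Lemma \ref{lem:flow}. The fields $u$ and $b$ depend linearly on $\omega(t)$ and are bounded by $C\normi{\omega(t)}$. So they are also jointly continuous in space and time.

\begin{proof}[Proof of Theorem \ref{thm:acute}]
(a) By Lemma \ref{lem:upper}(a), $u$ is log-Lipschitz on $\cl\Omega$. Hence on each bounded time interval $\omega(t)$ is bounded in some H\"older space. By Lemma \ref{lem:upper}(b), the quantity $L(t)=\int_0^t\normi{\nabla u(t')}\,dt'$ is finite. Gronwall's lemma, applied to nearby interior trajectories, gives
\[
\normi{\nabla\omega(t)}\le\normi{\nabla\omega_0}e^{L(t)}.
\]
Since $\Omega$ is a Lipschitz domain, $[\omega(t)]_1\le C\normi{\nabla\omega(t)}$. Now \eqref{eq:grad} with $\alpha=1$ and $\ell=\frac12e^{-L(t)}$ yields
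\[
L'(t)\le\kappa L(t)+C\|\omega_0\|_{W^{1,\infty}},
\]
and \eqref{eq:upper} follows.

\medskip
(b) Write $\omega=1+\eta\rho$, so that $\rho$ is transported and $0\le\rho\le1$. The constants $C_1,\dots,C_4$ below do not depend on $\eta$, $p_0$ or $\delta$.

\smallskip
\emph{Step 1. The perturbation never enters the triangle.}
Let $(p(t),0)$ be the boundary trajectory starting from $(p_0,0)$. If $\delta$ is small, Lemma \ref{lem:edge} gives $-2\lambda p\le\dot p\le-\lambda p/2$. So
\begin{equation}\label{eq:p}
0<p(t)\le p_0e^{-\lambda t/2}.
\end{equation}
We claim that
\begin{equation}\label{eq:clean}
\rho(\cdot,t)=0\quad\text{on }\Tri(p(t)).
\end{equation}
Let $\gamma$ be a trajectory with $\gamma(t)\in\Tri(p(t))$. Suppose that it lies outside the moving triangle at some earlier time, and let $t_1<t$ be the last such time. Since $\gamma$ stays in $\Omega$, we have $\gamma_1(t_1)=p(t_1)$ and $0<\gamma_2(t_1)<p(t_1)\tan\theta$. For small $\delta$, \eqref{eq:shear} gives $\dot\gamma_1(t_1)>\dot p(t_1)$. This contradicts $\gamma_1<p$ on $(t_1,t]$. Hence $\gamma(0)\in\Tri(p_0)$, and \eqref{eq:clean} follows.

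\smallskip
\emph{Step 2. The motion relative to $p(t)$.}
Let $R=p(t)\sin\theta$. For $y=x-p(t)$ with $y_1>0$ we define coordinates $(s,q)$ by
\[
y=p(t)e^{-s}(1,q).
\]
In these coordinates
\begin{equation}\label{eq:measure}
\frac{y_1y_2}{|y|^4}\,dy=\frac{q}{(1+q^2)^2}\,dq\,ds,
\qquad
\frac{2\eta}\pi\int_0^Q\frac{q\,dq}{(1+q^2)^2}=\kappa\frac{Q^2}{1+Q^2}.
\end{equation}
Put
\[
J(s,t)=\lambda+\frac{2\eta}\pi\int_{B^+_{R/2}\cap\{z_1>p(t)e^{-s}\}}
\frac{z_1z_2}{|z|^4}\rho(p(t)+z,t)\,dz .
\]
This function is continuous, and by \eqref{eq:measure}
\begin{equation}\label{eq:J}
J\ge\lambda,\qquad 0\le J(s',t)-J(s,t)\le\kappa(s'-s)\quad\text{for }s\le s' .
\end{equation}

By \eqref{eq:clean}, only the quadrant $z_1>0$ contributes to the integral $I$ in Lemma \ref{lem:edge}. In that quadrant, the domains of integration for $I(|y|)$ and $J(s,t)$ differ by subsets of $\{z_1\le y_1\le|z|\}$ and $\{y_1\le|z|\le|y|\}$. With respect to the measure in \eqref{eq:measure}, these two sets have mass $\frac14$ and $\frac14\log(1+q^2)$. Thus
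\[
\lambda+\eta I(|y|)=J(s,t)+O(\eta(1+q)).
\]
Along a trajectory, $\dot s=\dot p/p-\dot y_1/y_1$ and $\dot q=(\dot y_2-q\dot y_1)/y_1$. So as long as $y_1>0$ and $|y|<R/4$, Lemma \ref{lem:edge} gives
\begin{equation}\label{eq:sq}
|\dot s-(J-\lambda-q)|\le\ve(1+q),\qquad
|\dot q-(2Jq-q^2)|\le\ve(1+q^2),
\end{equation}
where $J=J(s,t)$ and $\ve=\ve(t)=C_1(\eta+p(t)^{\beta-2})$. We take $\delta$ so small that
\begin{equation}\label{eq:small}
\ve\le\min\{1/6,\ \lambda^2/16\},\qquad\kappa\le\min\{1,\ \lambda/8\}.
\end{equation}

\smallskip
\emph{Step 3. A moving region on which $\rho=1$.}
Set
\[
\mu=\kappa\frac{\lambda^2}{1+\lambda^2},\qquad K=\frac{16}\lambda,\qquad
s_0=\log\frac{5(1+\lambda)}{\sin\theta}.
\]
Let $N_0>0$ be a constant depending only on $\Omega$, to be fixed in Step 4. By \eqref{eq:J}, the equations
\begin{equation}\label{eq:spm}
\begin{aligned}
\dot s_-&=J(s_-,t)-\lambda+2\ve, & s_-(0)&=s_0,\\
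\dot s_+&=J(s_+,t)-\lambda-(K+2)\ve,\qquad & s_+(0)&=s_0+N_0
\end{aligned}
\end{equation}
have global solutions, and $s_-\ge s_0$. Define
\[
E(t)=\{(s,q):\ s\ge s_-,\ \ 0\le q\le\lambda+\mu(s-s_-),\ \ s+Kq\le s_+\}.
\]
At a point of $E(t)$, with $\sigma=s-s_-\ge0$, we have
\[
|y|\le pe^{-s_0}e^{-\sigma}(1+\lambda+\sigma)\le(1+\lambda)pe^{-s_0}=R/5 .
\]
So \eqref{eq:sq} is valid on $E(t)$. We require $\delta\le e^{-s_0-N_0}$. Then $\rho_0=1$ in the interior of $E(0)$ by \eqref{eq:data}. We claim that for all $t\ge0$
\begin{equation}\label{eq:full}
\rho(\cdot,t)=1\quad\text{in the interior of }E(t).
\end{equation}

First observe that \eqref{eq:full} at a given time implies
\begin{equation}\label{eq:qJ}
q\le J(s,t)\quad\text{on }E(t)
\end{equation}
at that time. This is clear if $q\le\lambda$. If $q>\lambda$, then $[s_-,s]\times[0,\lambda]\subset E(t)$, and \eqref{eq:measure} gives $J(s,t)\ge\lambda+\mu(s-s_-)\ge q$.

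Conversely, suppose that $q\le\frac32J(s,t)$ on $E(t)$ for all $t<T$. We show that \eqref{eq:full} holds at time $T$. For $t<T$, \eqref{eq:sq} and \eqref{eq:small} show that a trajectory in $E(t)$ satisfies
\[
J-\lambda-2q-\ve\le\dot s\le J-\lambda+\ve,\qquad\dot q\ge\tfrac14Jq-\ve .
\]
On the side $s=s_-$ this gives
\[
\frac d{dt}(s-s_-)\le-\ve<0 .
\]
On the side $s+Kq=s_+$ we have $J(s_+,t)-J(s,t)\le\kappa Kq$, so
\[
\frac d{dt}(s+Kq-s_+)\ge\Big(\frac{K\lambda}4-K\kappa-2\Big)q+\ve\ge\ve>0 .
\]
On the side $q=\lambda+\mu(s-s_-)$ we have $q\ge\lambda$ and $\dot s-\dot s_-\le J$, so
\[
\frac d{dt}\big(q-\mu(s-s_-)\big)\ge\Big(\frac\lambda4-\mu\Big)J-\ve\ge\frac{\lambda^2}8-\ve>0 .
\]
Thus a trajectory that lies on one of these three sides at a time $t_1<T$ is outside $E(t)$ for $t$ slightly larger than $t_1$. Interior trajectories never meet the fourth side $q=0$. As in Step 1, it follows that a trajectory in the interior of $E(T)$ at time $T$ started in the interior of $E(0)$. So \eqref{eq:full} holds at time $T$.

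Now suppose that $q\ge\frac32J(s,t)$ at some point of some $E(t)$. By compactness and continuity there is a first time $T$ at which this happens. By what we have just shown, \eqref{eq:full} and hence \eqref{eq:qJ} hold at time $T$. This is a contradiction, since $J>0$. Therefore $q<\frac32J$ on $E(t)$ for all $t$, and \eqref{eq:full} is proved.

\smallskip
\emph{Step 4. The growth rate.}
Let $N=s_+-s_-$. As long as $N>0$, we obtain from \eqref{eq:measure}, \eqref{eq:spm} and \eqref{eq:full} that
\begin{equation}\label{eq:N}
\dot N\ge\kappa\int_0^N\frac{Q(\sigma)^2}{1+Q(\sigma)^2}\,d\sigma-(K+4)\ve,
\qquad Q(\sigma)=\min\Big\{\lambda+\mu\sigma,\ \frac{N-\sigma}K\Big\}.
\end{equation}
We use this inequality twice. First, $Q\ge\lambda$ for $\sigma\le N-K\lambda$. The ratio $\eta/\mu$ depends only on $\theta$, so by \eqref{eq:p}
\[
\dot N\ge\mu(N-C_2)-C_3e^{-\nu t},\qquad\nu=\lambda(\beta-2)/2>0 .
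\]
Hence $\frac d{dt}\big(e^{-\mu t}(N-C_2)\big)\ge-C_3e^{-\nu t}$. We fix $N_0=C_2+C_3/\nu+1$. Then $N$ stays positive, and
\begin{equation}\label{eq:Nfirst}
N(t)\ge e^{\mu t}\quad\text{for all }t\ge0 .
\end{equation}

Second, we have
\[
\int_0^N\frac{d\sigma}{1+Q(\sigma)^2}
\le\int_0^\infty\frac{d\sigma}{1+\mu^2\sigma^2}+\int_0^\infty\frac{d\sigma}{1+\sigma^2/K^2}
=\frac\pi2\Big(\frac1\mu+K\Big).
\]
So \eqref{eq:N} also gives $\dot N\ge\kappa N-C_4$. Define $t_0$ by $e^{\mu t_0}=1+C_4/\kappa$. Then $N(t_0)\ge1+C_4/\kappa$, and therefore $N(t)\ge e^{\kappa(t-t_0)}$ for $t\ge t_0$. The same bound holds for $t\le t_0$ by \eqref{eq:Nfirst}.

By \eqref{eq:clean}, \eqref{eq:full} and continuity, $\omega(\cdot,t)$ equals $1$ at $(p,0)$ and $1+\eta$ at $(p+pe^{-s_+},0)$. Both points lie in the closure of the convex set $\Omega\cap B(0,2p_0e^{-\lambda t/2})$, and their distance is at most $e^{-N(t)}$. This proves \eqref{eq:lower} with $c=e^{-\kappa t_0}$. The last assertion of (b) follows from \eqref{eq:upper} and \eqref{eq:lower}.
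\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obtuse}]
Part (a) follows from Lemma \ref{lem:flow}, as noted at the beginning of this section. In the rest of the proof, constants may depend on $\omega_0$.

(b) Extend $\psi$ oddly across both edges. Then $u(0,t)=0$, so the vertex is fixed by the flow and $\omega(0,t)=\omega_0(0)$. By \eqref{eq:odd} and part (a),
\[
-\frac{u_1((x_1,0),t)}{x_1}
=\frac4\pi\int_{\Omega\cap\{x_1<|z|<r_0/2\}}\frac{z_1z_2}{|z|^4}\omega(z,t)\,dz+O(1)
=\Big(\frac2\pi\omega_0(0)+o(1)\Big)\log\frac1{x_1}
\]
as $x_1\downarrow0$, uniformly on bounded time intervals.

Fix $t>0$ and let $(\gamma_1,0)$ be the boundary trajectory with $\gamma_1(t)=x_1$. As $x_1\downarrow0$, it tends to $0$ uniformly on $[0,t]$. So on this interval the derivative of $\log\log(1/\gamma_1)$ is $\frac2\pi\omega_0(0)+o(1)$, and
\[
\frac{\log\gamma_1(0)}{\log x_1}\to\exp\Big(-\frac2\pi\omega_0(0)t\Big).
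\]
Since $|\omega((x_1,0),t)-\omega(0,t)|\approx\gamma_1(0)$, we obtain \eqref{eq:right}.

(c) We use Lemma \ref{lem:obtuse}. At $t=0$ the function $\phi$ is negative and subharmonic in an upper half-disk, and it vanishes on the diameter. Hopf's lemma gives $V<0$ at $\tau=t=0$. By continuity, $V<0$ for all small $|\tau|$ and $t$. Hence for small $t>0$ the extended trajectory that is at the vertex at time $t$ started at a point with $\tau>0$. That is,
\begin{equation}\label{eq:through}
\Phi_t^{-1}(0)=(X_1,0)\quad\text{with }X_1>0\text{ small}.
\end{equation}

Fix such a $t$, and write $\Phi_t^{-1}(x_1,0)=(X_1',0)$ for small $x_1>0$. On this edge $\tau$ is a constant multiple of $x_1^{2-\beta}$. By \eqref{eq:tangent}, the difference $D$ between the $\tau$-coordinates of the two trajectories satisfies $D(0)\ge D(t)^{\exp(Ct)}$. The coordinate $\tau$ is a smooth function along the edge near $X_1$, and $\partial_1\omega_0\ne0$ there. Therefore
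\[
|\omega((x_1,0),t)-\omega(0,t)|\ge c|X_1'-X_1|\ge c(t)\,x_1^{(2-\beta)\exp(Ct)}
\]
for small $x_1$, with $c(t)>0$. For small $t$ the exponent is less than $\alpha$.
\end{proof}

\begin{rem}\label{rem:reentrant}
The reflection used in \cite{IMY2} shows that Theorem \ref{thm:obtuse}(a) cannot be extended to any angle in $(\pi,2\pi)$. Let $\Omega$ be a triangle with an obtuse angle $\theta$ at $0$, and let $\omega_0$ be the distance to the line containing the edge $\arg x=\theta$. By \eqref{eq:through}, $\omega(0,t)>0$ for small $t>0$. Odd reflection across that edge gives a solution with linear initial vorticity on a quadrilateral with a corner of angle $2\theta$. For small $t>0$ this solution has the two different limits $\pm\omega(0,t)$ at the vertex.
\end{rem}

\end{document}
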